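\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand\pr{\noindent\textit{Proof} : }
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\OO{\mathbb{O}}
\newcommand\PP{\mathbb{P}}
\newcommand\NS{\operatorname{NS}}

\begin{document}
\title{Quaternions, octonions and K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quaternionic Heisenberg group of dimension $4n+3$ contains a lattice which is a K\"ahler group if and only if $n\geq 2$. The octonionic Heisenberg group contains no such lattice. Together with the known case of the ordinary Heisenberg groups, this determines the rank one symmetric spaces whose horospherical groups have K\"ahler lattices.
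\end{abstract}

\maketitle

\section{Introduction}

The horospheres of the hyperbolic spaces over $\CC$, $\HH$ and $\OO$ are two-step nilpotent Lie groups: the ordinary, quaternionic and octonionic Heisenberg groups. In this note we decide which of them contain a \emph{K\"ahler lattice}, that is, a lattice isomorphic to the fundamental group of a compact K\"ahler manifold.

\begin{thm}
$1)$ For $n\geq 2$, every lattice commensurable with the integral points of the quaternionic Heisenberg group of dimension $4n+3$ is the fundamental group of a smooth projective surface. The same holds for the indefinite forms of this group, and for the Heisenberg group of complex dimension $2n+1$.

$2)$ For $n=1$ these groups contain no K\"ahler lattice.

$3)$ The octonionic Heisenberg group, of dimension $15$, contains no K\"ahler lattice.
\end{thm}

Part 2) is elementary and is included for completeness (\S 2). Part 3) comes from a sign computation on the Albanese image (\S 3). For part 1) we take the quotient by $\Z/3$ of a product of $3n$ curves of genus $2$. An \'etale cover of this quotient has $2n$ rational maps to $\PP^2$ (\S 5), and the required variety is cut out by the inverse images of $2n$ lines (\S 6). We compute its fundamental group with a Lefschetz theorem proved in \S 4.

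The first nilpotent K\"ahler groups which are not virtually abelian were found by Campana \cite{C} and by Carlson and Toledo \cite{CT}, in connection with a construction of Sommese and Van de Ven \cite{SV}. Their work shows that the ordinary Heisenberg group of dimension $2k+1$ has a K\"ahler lattice exactly when $k\geq 4$. To our knowledge the cases of $\HH$ and $\OO$ had remained open; see \cite{A} for the general problem of recognizing K\"ahler groups among lattices in Lie groups. The closest obstruction is that of Causin and Pirola \cite{CP}, who bound the kernel of the cup product by viewing it as a space of Hermitian forms. For irregularity $4$ their bound is $7$, which just fails to exclude the octonions. Combining the Theorem with \cite{C} and \cite{CT}, we see that \emph{a non-abelian horospherical group $N$ of rank one has a K\"ahler lattice if and only if $\dim N/[N,N]\geq 8$ and $N$ is not octonionic}.

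\section{The Heisenberg groups}

Let $V$ be a finite-dimensional $\Q$-vector space and $K$ a subspace of $\wedge^2V^*$. The transpose $\wedge^2V\to K^*$ makes $V\oplus K^*$ a two-step nilpotent Lie algebra. We write $N(V,K)$ for the corresponding simply connected real Lie group. The rational structure singles out a commensurability class of lattices, which we call \emph{standard}.

Let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the imaginary units of the algebra $\HH_\Q$ of rational Hamilton quaternions. Fix signs $\varepsilon_1,\dots,\varepsilon_n$ and an integer $m\in\{2,3\}$. Take $V=\HH_\Q^n$, and let $K$ be spanned by the forms
\begin{equation}\label{forms}
(x,y)\longmapsto\sum_{i=1}^n\varepsilon_i\langle \mathbf i_kx_i,y_i\rangle\ ,\qquad 1\leq k\leq m\ .
\end{equation}
For $m=3$ we get the quaternionic Heisenberg group if the signs are all equal, and its indefinite forms otherwise. For $m=2$ we always take $\varepsilon_i=1$, and we get the Heisenberg group of complex dimension $2n+1$, with its rational structure over $\Q(i)$. The octonionic group is given by $V=\OO_\Q$ and the seven forms $\omega_k(x,y)=\langle L_kx,y\rangle$, where $L_1,\dots,L_7$ are the left multiplications by the imaginary units.

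For a connected manifold $M$ with finitely generated fundamental group $\pi$, put
\[K(M)=\ker\bigl(\wedge^2H^1(M,\Q)\to H^2(M,\Q)\bigr)\ .\]
This space depends only on $\pi$: it is dual to $([\pi,\pi]/[\pi,[\pi,\pi]])\otimes\Q$, compatibly with the commutator map (\cite{S}; \cite{ABCKT}, Ch.~3). So if $\pi$ is nilpotent of class $\leq 2$, it has a subgroup of finite index which is a standard lattice in $N(H_1(M,\Q),K(M))$. Any other standard lattice is carried into this subgroup by an automorphism $(v,z)\mapsto(sv,s^2z)$, with $s$ a sufficiently divisible integer. Using \'etale covers and hyperplane sections, we see that part 1) of the Theorem reduces to the following statement.

\begin{prop}\label{main}
For $n\geq 2$ there is a smooth projective variety $X$ of dimension $n$ such that $\pi_1(X)$ is nilpotent of class $2$ and $(H_1(X,\Q),K(X))$ is isomorphic to the pair $(V,K)$ defined by $(\ref{forms})$.
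\end{prop}

This will be proved in \S 6. As for part 2), let $X$ be a compact K\"ahler manifold with $b_1=4$. If the Albanese map is surjective, then $K(X)=0$. Otherwise its image is a curve and $\dim K(X)\geq 5$. Thus $K(X)$ cannot have dimension $2$ or $3$.

\section{The octonionic group}

In this section coefficients are real. The operators $L_k$ on $V=\OO$ are skew-symmetric, anticommute, and have square $-1$. The products $L_kL_l$ $(k<l)$ span the Lie algebra $\mathfrak{spin}_7$ and generate the algebra $\operatorname{End}(V)$.

The stabilizer of $K$ in $\mathfrak{gl}(V)$ is $\R\oplus\mathfrak{spin}_7$. Indeed, the determinant of $\sum z_k\omega_k$ is $|z|^8$, so the stabilizer acts on $K$ by infinitesimal similitudes. All of these are induced by $\R\oplus\mathfrak{spin}_7$. An endomorphism which annihilates every $\omega_k$ commutes with the $L_kL_l$, so it is a scalar, hence zero.

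\begin{prop}
There is no compact K\"ahler manifold $X$ such that $(H_1(X,\R),K(X)\otimes\R)$ is isomorphic to the octonionic pair $(V,K)$.
\end{prop}

\pr Suppose that $X$ exists, and let $a$ be its Albanese map. The tangent space of the Albanese torus is $V$, with a complex structure $J$. Since $K$ is a sub-Hodge structure, $J$ lies in its stabilizer, and since $J$ has trace zero it lies in $\mathfrak{spin}_7$. After conjugation, $J=xL_1L_2+yL_3L_4+zL_5L_6$. The eigenvalues $i(\pm x\pm y\pm z)$ all have modulus $1$, so only one of $x,y,z$ is nonzero. We may therefore assume that $J=L_1L_2$.

Then $L_1$ and $L_2$ anticommute with $J$, so $\omega_1$ and $\omega_2$ are real parts of holomorphic $2$-forms. Their pull-backs to $X$ are exact, hence identically zero. So for $x\in X$ the complex subspace $P=da(T_xX)$ is orthogonal to $L_1P$, and $\dim_\CC P\leq 2$. The image of $a$ is not a curve, since otherwise $K$ would contain the $12$-dimensional space of real parts of $(2,0)$-forms. Thus for $x$ general we have $\dim_\CC P=2$ and $V=P\oplus L_1P$.

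Let $k\geq 3$. The form $\omega_k$ has type $(1,1)$, and $\omega_k(v,Jv)=-\langle JL_kv,v\rangle$. The symmetric operator $JL_k$ has trace zero, because it anticommutes with $L_l$ for $l\geq 3$, $l\neq k$. It commutes with $L_1$, so the associated quadratic form has the same trace on $P$ and on $L_1P$. Hence this trace is zero, and the two eigenvalues of $\omega_{k|P}$ are opposite. If $\Omega$ is a K\"ahler form on $X$, it follows that
\[(a^*\omega_k)^2\wedge\Omega^{\dim X-2}\leq 0\ ,\]
with equality at a general point only if $\omega_{k|P}=0$. The integral of this form is zero, since $a^*\omega_k$ is exact.

Thus all seven forms $\omega_k$ vanish on $P$. For $v\neq 0$ in $P$, the vector $Jv$ is then orthogonal to $v,L_1v,\dots,L_7v$. These vectors form a basis of $V$, a contradiction.\qed

\medskip
This proves part 3) of the Theorem.

\section{Inverse images of lines}

We will use the following lemma of Nori (\cite{N}, Lemma 1.5). Let $f:M\to M'$ be a dominant morphism of smooth irreducible varieties. Then $f$ is a topological fibre bundle over a dense Zariski open set. If moreover the general fibre $F$ is connected, and every fibre outside a subset of codimension $\geq 2$ of $M'$ contains a point where $f$ is submersive, then the sequence $\pi_1(F)\to\pi_1(M)\to\pi_1(M')\to 1$ is exact.

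Let $W$ be a smooth irreducible quasi-projective variety with morphisms $\psi_1,\dots,\psi_r:W\to\PP^2$. For $J\subset\{1,\dots,r\}$ put $\psi_J=(\psi_j)_{j\in J}$. Consider the following conditions:

\smallskip
(A) each $\psi_j$ is dominant with irreducible general fibre, and $\dim\psi_J(W)\geq|J|+2$ when $|J|\geq2$;

(B) $\dim\psi_J(G)\geq|J|$ for every prime divisor $G\subset W$ and every $J$;

(C) for each $j$, all but finitely many fibres of $\psi_j$ contain a point where $\psi_j$ is submersive.

\begin{prop}\label{lef}
Assume {\rm(A)}, {\rm(B)} and {\rm(C)}. For general lines $R_1,\dots,R_r$, the variety $\bigcap\psi_j^{-1}(R_j)$ is smooth and irreducible of codimension $r$, and its inclusion in $W$ induces an isomorphism on $\pi_1$.
\end{prop}

\pr Put $W_R=\psi_r^{-1}(R)$. For a general line $R$ it is smooth and irreducible, by Bertini's theorem. By induction it suffices to prove that $\pi_1(W_R)\to\pi_1(W)$ is bijective, and that the restrictions of $\psi_1,\dots,\psi_{r-1}$ to $W_R$ satisfy (A), (B) and (C).

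\smallskip
For the first point we follow the method of Zariski and van Kampen. Let $o\in\PP^2$ be general and put $F=\psi_r^{-1}(o)$. Let $W'$ be the blow-up of $W$ along $F$, so that $\pi_1(W')=\pi_1(W)$. The lines through $o$ define a morphism $W'\to\PP^1$ with fibres $W_R$, and $W'$ contains $F\times\PP^1$. A point of $F$ gives a section $\sigma$. For \emph{every} line $R$ through $o$, each component of $W_R$ dominates $R$, by (B). As $\psi_r$ is smooth with irreducible fibres over a Zariski neighbourhood of $o$, all the fibres of $W'\to\PP^1$ are irreducible and reduced.

Let $U\subset\PP^1$ be an affine open set over which $W'$ is a fibre bundle. The section gives $\pi_1(W'_U)=\pi_1(W_R)\rtimes\pi_1(U)$. For $R$ general, (C) and Nori's lemma applied to $W_R\to R$ show that $\pi_1(F)\to\pi_1(W_R)$ is onto. Since $F\times U\subset W'_U$, the product is therefore direct. The kernel of $\pi_1(W'_U)\to\pi_1(W')$ is normally generated by one meridian for each missing fibre, and we can take these meridians in $\sigma$. So this kernel is the factor $\pi_1(U)$, and $\pi_1(W_R)\cong\pi_1(W)$.

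\smallskip
Now let $J\subset\{1,\dots,r-1\}$ be nonempty. If $M\subset W$ is irreducible and $R$ is general, every component $M'$ of $M\cap W_R$ satisfies
\begin{equation}\label{dim}
\dim\psi_J(M')=\min\bigl(\dim\psi_J(M),\ \dim\psi_{J\cup\{r\}}(M)-1\bigr)\ .
\end{equation}
Indeed, the variety of pairs $(x,R)$ with $x\in M\cap W_R$ is irreducible. At a general pair, $T_xM'$ is a general hyperplane of $T_xM$ containing the kernel of $d(\psi_{r|M})$, and (\ref{dim}) is the rank of $d\psi_J$ on such a hyperplane.

Formula (\ref{dim}) with $M=W$ gives the dimension statements in (A). For $j<r$ the map $\psi_r$ is dominant on the general fibre of $\psi_j$, so Bertini's theorem gives the irreducibility statement.

For (B), let $W^0\subset W$ be the open set where all the $d\psi_I$ have their generic rank, and let $G'$ be a prime divisor of $W_R$. On $W^0$ the map $d\psi_{J\cup\{r\}}$ has rank $\geq|J|+3$, so $d\psi_J$ has rank $\geq|J|+1$ on $\ker d\psi_r\subset TW_R$. This gives (B) if $G'$ meets $W^0$. Otherwise, $R$ being general, $G'$ is a component of $G\cap W_R$ for one of the finitely many prime divisors $G\subset W\smallsetminus W^0$. We then apply (\ref{dim}) and condition (B) for $G$.

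For (C), fix $j<r$ and let $F_y$ be the set of points of $\psi_j^{-1}(y)$ where $\psi_j$ is submersive. Call a pair $(y,R)$ \emph{good} if $\psi_{r|F_y}$ meets $R$ transversally at some point. At such a point $\psi_{j|W_R}$ is submersive. If $y$ is general in $\PP^2$, then $\psi_{r|F_y}$ is dominant, so only finitely many $R$ are bad. If $y$ is general on a given curve, then by (C) the sets $F_y$ sweep out a divisor. By (B) for $\{j,r\}$, the differential of $\psi_{r|F_y}$ is then not identically zero, so the general $R$ is good. Therefore the constructible set of bad pairs has dimension $\leq 2$, and a general line belongs to finitely many bad pairs.\qed

\section{A product of curves of genus two}

Put $\rho=e^{2\pi i/3}$, $\Lambda=\Z[\rho]^2$ and $B=\CC^2/\Lambda$. Multiplication by $\rho$ on $B$ has a set $\Phi$ of $9$ fixed points. Let $T_1,\dots,T_4\subset B$ be the two axes and the graphs of $1$ and $e^{\pi i/3}$. We have $T_i\cdot T_j=1$ for $i\neq j$, so these classes form a basis of $\NS(B)_\Q$. Their translates through the points of $\Phi$ are $12$ elliptic curves, whose union we denote by $\mathcal E$.

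By \cite{RU}, Prop.~3.1, the quotient by $\rho$ of the blow-up of $B$ along $\Phi$ is the blow-up of $\PP^2$ at the $12$ triple points of the dual Hesse arrangement. The components of $\mathcal E$ are contracted to these $12$ points, and the exceptional curve $\PP(T_wB)$ over $w\in\Phi$ maps isomorphically onto a line $\ell_w$ of the arrangement. The resulting rational map $h:B\dashrightarrow\PP^2$ restricts to an \'etale triple cover $B\smallsetminus\mathcal E\to\PP^2\smallsetminus\bigcup\ell_w$.

The inverse image of a general line is a smooth irreducible curve, which meets each $T_i$ transversally in three points of $\Phi$ and nowhere else. Its class is therefore $\theta=T_1+\dots+T_4$. On $\theta^\perp=\{\sum t_iT_i\mid\sum t_i=0\}$ the intersection form is $-\sum t_i^2$, so $\theta^\perp$ has a rational basis $\alpha_1,\alpha_2,\alpha_3$ with $\alpha_k\cdot\alpha_l=-\delta_{kl}$. By the usual linear algebra of hyperk\"ahler triples, there is an identification $\Lambda_\Q\cong\HH_\Q$ under which each $\alpha_k$ is a rational multiple of $\langle\mathbf i_kx,y\rangle$.

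Let $\eta$ be the primitive ample class proportional to $\theta$ if $m=3$, and to $\theta+\alpha_3$ if $m=2$. In both cases,
\begin{equation}\label{perp}
\theta^\perp\cap\eta^\perp=\langle\alpha_1,\dots,\alpha_m\rangle\quad\text{in }\NS(B)_\Q\ .
\end{equation}

\begin{prop}\label{curves}
There are curves $C_1,C_2$ of genus $2$ and maps $f_i:C_i\to B$, with $f_{i*}[C_i]$ proportional to $\eta$, such that the subgroups $M_i=f_{i*}H_1(C_i,\Z)$ have finite index in $\Lambda$ and $M_1+M_2=\Lambda$.
\end{prop}

\pr View $\eta$ in $H_2(B,\Z)=\wedge^2\Lambda$, and choose a basis of $\Lambda$ with $\eta=b_1\wedge b_2+d\,b_3\wedge b_4$. The alternating form inverse to $\eta$, with the appropriate sign, is a principal polarization for each of the lattices
\[M'_1=\langle b_1,b_2,b_3,db_4\rangle\ ,\qquad M'_2=\langle b_1,b_2,db_3,b_4\rangle\ .\]
Choose distinct primes $l_1,l_2$ not dividing $d$. The group $\mathrm{Sp}_4(\Z[1/l_i])$ is dense in $\mathrm{Sp}_4(\R)$, and Jacobians form a nonempty open subset of the Siegel space. So there is $\gamma_i\in\mathrm{Sp}(M'_i\otimes\Z[1/l_i])$ such that $\CC^2/\gamma_iM'_i$ is the polarized Jacobian of a curve $C_i$. Multiplication by a large power of $l_i$ is an isogeny from this Jacobian to $B$, and we let $f_i$ be its restriction to $C_i$. The lattices $M_i$ and $M'_i$ agree at all primes except $l_i$, so $M_1+M_2$ and $\Lambda$ agree at every prime.\qed

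\medskip
Each $f_i$ is an immersion, and its Gauss map $C_i\to\PP^1$ is the hyperelliptic cover. Fix $n\geq 2$ and put $(C_i,f_i,M_i)=(C_2,f_2,M_2)$ for $3\leq i\leq n$. Let $Y=\prod C_i$, $A=B^n$, and $f=\prod f_i:Y\to A$. The map $f$ induces an isomorphism on $H_1(-,\Q)$.

We may assume that at least half of the signs $\varepsilon_i$ are positive, and that these come first. Let $d_1$ be a prime not dividing $[\Lambda:M_1]$, and put $d_i=\varepsilon_i$ for $i\geq 2$. The sums $s_j=d_1+\dots+d_j$ are positive. The vectors
\[\lambda_1=(1,\dots,1)\ ,\qquad\lambda_j=(\underbrace{1,\dots,1}_{j-1},-\varepsilon_js_{j-1},0,\dots,0)\quad(2\leq j\leq n)\]
are orthogonal for the form $\sum d_it_i^2$, with nonzero squares $\nu_1=s_n$ and $\nu_j=\varepsilon_js_{j-1}s_j$. We view them as homomorphisms $A\to B$. The first two entries of each $\lambda_j$ are nonzero, and our choice of $d_1$ gives
\begin{equation}\label{onto}
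\lambda_j(M_1\oplus\dots\oplus M_n)=\Lambda\ .
\end{equation}
By orthogonality, for $\alpha\in\NS(B)_\Q$ we have
\begin{equation}\label{sharp}
\alpha^\sharp:=\sum_id_i^{-1}\mathrm{pr}_i^*\alpha=\sum_j\nu_j^{-1}\lambda_j^*\alpha\quad\text{in }H^2(A,\Q)\ .
\end{equation}

For $(x_0,x_1,x_2)\in Y^3$ put $a_k=f(x_k)$. Let $Z$ be the connected component of
\[\{(x_0,x_1,x_2,p)\in Y^3\times A\mid(1-\rho)p=a_0+a_1+a_2\}\]
which contains the points $(x,x,x,(1-\rho^2)f(x))$. It is an \'etale Galois cover of $Y^3$, whose group $\mathcal T\subset A$ is the image of $(1-\rho)^{-1}\bigoplus M_i$. The automorphism $g(x_0,x_1,x_2,p)=(x_1,x_2,x_0,p)$ preserves $Z$. Define $u,u':Z\to A$ by $u=p+\rho^2a_1-a_2$ and $u'=p-a_1+\rho^2a_2$. Then
\[(1-\rho)u=a_0+\rho^2a_1+\rho a_2\ ,\quad(1-\rho)u'=a_0+\rho a_1+\rho^2a_2\ ,\quad u\circ g=\rho u\ ,\quad u'\circ g=\rho^2u'\ .\]
This gives $2n$ maps $Z\to B$, in two groups: $\varphi_j=\lambda_j\circ u$ and $\varphi_{n+j}=\lambda_j\circ u'$, for $1\leq j\leq n$.

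\begin{prop}\label{rank}
{\rm a)} Each $\varphi_j$ is submersive outside a subset of codimension $\geq 5$, and has irreducible general fibre.

{\rm b)} For $J\neq\varnothing$, $d\varphi_J$ has rank $\geq|J|+1$ outside a subset of codimension $\geq 2$.

{\rm c)} For $|J|\geq 2$, the generic rank of $d\varphi_J$ is $\geq|J|+2$.

{\rm d)} Three linearly independent forms $\varphi_{j_t}^*\xi_t$ $(t=1,2,3)$, with $\xi_t\in H^0(B,\Omega^1_B)$, are pointwise independent outside a subset of codimension $\geq 3$.
\end{prop}

\pr Index the $3n$ curve factors of $Y^3$ by $l=(i,k)$, with $1\leq i\leq n$ and $0\leq k\leq 2$. The three indices with given $i$ form the $i$-th \emph{block}. Let $c$ be the $2n\times 3n$ matrix with entries $c_{j,l}=\lambda_{ji}\rho^{-k}$ and $c_{n+j,l}=\lambda_{ji}\rho^{k}$. Its rows are independent, the three columns of each block add up to zero, and all entries in the first two blocks are nonzero.

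At a point of $Z$, let $\tau_l\in\CC^2$ span the tangent direction of the $l$-th curve. The map $([\tau_l]):Z\to(\PP^1)^{3n}$ is finite and surjective. If $c_l\in\CC^J$ denotes the $l$-th column restricted to the rows in $J$, the image of $d\varphi_J$ is spanned by the vectors $\tau_l\otimes c_l$.

\smallskip
a) At a critical point of $\varphi_j$ the six directions in the first two blocks coincide, which is a condition of codimension $5$. So the finite part of the Stein factorization of $\varphi_j$ is unramified in codimension $1$, hence \'etale. For $\mu\in\bigoplus M_i$, a loop in $Y^3$ with class $(\mu,0,-\mu)$ lifts to a loop in $Z$ whose image under $u$ has class $\mu$. The same holds for $u'$ with $(\mu,-\mu,0)$. By (\ref{onto}), $\varphi_j$ is surjective on $\pi_1$, so its fibres are connected.

\smallskip
b) Choose a linear form $\xi$ on $\CC^2$ and scale the $\tau_l$ so that $\xi(\tau_l)=1$ for all $l$. Then $\xi\otimes 1$ maps the image of $d\varphi_J$ onto $\CC^J$. If the rank is only $|J|$, every linear relation between the $c_l$ holds between the $\tau_l\otimes c_l$. The three columns of the first block are nonzero and have sum zero, so the three corresponding $\tau_l$ are equal. This is a condition of codimension $2$.

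\smallskip
c) There are independent columns $c_l,c_{l'}$ in different blocks, since otherwise all the columns would be proportional. The remaining columns still span $\CC^J$. At a point where $\tau_l=\tau_{l'}=(1,0)$ and all the other directions are $(0,1)$, the rank is $|J|+2$.

\smallskip
d) Identify $1$-forms on $Y^3$ with elements of $H^0(\Omega_B^1)\otimes\CC^{3n}$. Up to a constant, $\varphi_j^*\xi$ is the tensor product of $\xi$ with the $j$-th row of $c$. A form with support $I$ (a set of indices $l$) vanishes in codimension $|I|$. Let $\Xi$ be the span of our three forms, and $\Xi_I$ the subspace of those supported in $I$. The zeros of the forms in $\Xi$ with support $I$ sweep out a set of codimension $\geq|I|-\dim\Xi_I+1$. So it suffices to prove that $|I|\geq\dim\Xi_I+2$ whenever $\Xi_I\neq 0$.

If a nonzero combination of the three forms involves only one of the two groups of maps $\varphi_j$, its support is a union of blocks. If it involves both groups, one of them contributes a single term. Its components in each of the first two blocks are then $\rho^{-k}\xi+\rho^k\xi'$ with $(\xi,\xi')\neq(0,0)$, so its support has at least $4$ elements. This settles the case $\dim\Xi_I=1$. If $\dim\Xi_I=3$, then $|I|\geq 6$.

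It remains to exclude $\dim\Xi_I=2$ and $|I|=3$. In that case $I$ is a block and $\Xi_I$ involves only one group, so $\Xi_I=H^0(\Omega^1_B)\otimes v$ for some vector $v$. None of our three forms lies in $\Xi_I$, and $\Xi=\Xi_I\oplus\CC\,\varphi_{j_1}^*\xi_1$. Every decomposable tensor in $\Xi\smallsetminus\Xi_I$ has first factor proportional to $\xi_1$. Hence $\Xi\subset\xi_1\otimes\CC^{3n}$, a contradiction.\qed

\medskip
The fixed locus of $g$ is the disjoint union of the varieties
\[\Delta_t=\{(x,x,x,(1-\rho^2)f(x)+t)\mid x\in Y\}\ ,\qquad t\in\mathcal T\ ,\]
and $u=u'=t$ on $\Delta_t$. Choose local algebraic coordinates on the curves $C_i$. Near the diagonal of $Y^3$, write the coordinates of $x_k$ as
\[z+\rho^ksv+\rho^{2k}s^2w\ ,\qquad z,v,w\in\CC^n,\ v_1=1,\ s\in\CC\ .\]
This is a chart of a weighted blow-up of the diagonal, in which $g$ acts by $s\mapsto\rho s$. The quotient chart is smooth and contains a divisor with reduced equation $s^3=0$. Exchanging $x_1$ and $x_2$ gives a second divisor. Let $W_0$ be the union, in a suitable resolution of $Y^3/g$, of the smooth locus of $Y^3/g$ and of small dense open subsets of these two divisors.

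The \'etale cover $Z/g\to Y^3/g$ induces a connected \'etale cover $W^+\to W_0$. We denote by $G_t,G'_t\subset W^+$ the two divisors lying over $\Delta_t$. The map $p$ descends to a morphism $W^+\to A$, and $h\circ\varphi_j$ descends to a rational map $\psi_j:W^+\dashrightarrow\PP^2$.

\begin{prop}\label{bdry}
{\rm a)} $\pi_1(W^+)$ is abelian, and $p$ induces an isomorphism $H_1(W^+,\Q)\to H_1(A,\Q)$.

{\rm b)} The map $(\psi_1,\dots,\psi_{2n})$ sends each of $G_t$ and $G'_t$ dominantly to $\prod_j\ell_{\varphi_j(\Delta_t)}$. The map $\psi_j$ is submersive at the general point of $G_t$ if $j\leq n$, and at the general point of $G'_t$ if $j>n$.
\end{prop}

\pr a) The smooth locus of $Y^3/g$ has fundamental group $\pi_1(Y)^3\rtimes\langle g\rangle$, and the meridians of the two added divisors are conjugate to $g^{\pm1}$. Killing $g$ identifies the three commuting copies of $\pi_1(Y)$. Thus $\pi_1(W_0)=H_1(Y,\Z)$, on which $a_0+a_1+a_2$ induces $f_*$. The group $\pi_1(W^+)$ is a subgroup of finite index.

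\smallskip
b) By symmetry it suffices to treat $G_t$. Lift $f_i$ locally to $\CC^2$. Taylor's formula gives
\[(1-\rho)(u-t)=3s\bigl(U+O(s^3)\bigr)\ ,\qquad(1-\rho)(u'-t)=3s^2\bigl(U'+O(s^3)\bigr)\ ,\]
where $U,U'\in(\CC^2)^n$ have components
\[U_i=v_if_i'(z_i)\ ,\qquad U'_i=w_if'_i(z_i)+\tfrac12v_i^2f_i''(z_i)\ .\]
On $G_t$ we therefore have $\psi_j=[\lambda_j(U)]$ and $\psi_{n+j}=[\lambda_j(U')]$, once we know that these vectors are generically nonzero.

For $z_i$ general, $f_i'(z_i)$ and $f_i''(z_i)$ are independent. So $U$ is general up to a scalar, and $(\psi_1,\dots,\psi_n)$ is a dominant function of $(z,v)$.

Now fix a general $(z,v)$. As $w$ varies, $U'$ runs through a translate of $Q=\bigoplus\CC f'_i(z_i)$, whose class modulo $Q$ is general up to a scalar. Choose a line $L\subset\CC^2$ different from all the $\CC f'_i(z_i)$. Then $L^n=\bigcap\lambda_j^{-1}(L)$ is complementary to $Q$. Our translate meets $L^n$ in a single point, at which all the $\lambda_j$ are nonzero. Thus the map $w\mapsto([\lambda_j(U')])_j\in(\PP^1)^n$ has an isolated point in its fibre over $(L,\dots,L)$, and it is dominant.

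Finally, near a general point of $\ell_{\varphi_j(\Delta_t)}$, the cube of a linear coordinate on $B$ centred at $\varphi_j(\Delta_t)$ is a local equation of this line. For $j\leq n$ it pulls back to $s^3$ times a unit, which is a reduced equation of $G_t$. Since $G_t$ dominates the line, $\psi_j$ is submersive at its general point.\qed

\section{The quaternionic group}

Put $Z^\circ=Z\smallsetminus\bigcup_j\varphi_j^{-1}(\mathcal E)$. Since $\Phi\subset\mathcal E$, the automorphism $g$ acts freely on $Z^\circ$. Let $W\subset W^+$ be the union of $Z^\circ/g$ and of all the $G_t$ and $G'_t$. If the open subsets used to define $W_0$ are small enough, $W$ is open in $W^+$ and the $\psi_j$ are morphisms on $W$.

\begin{prop}\label{abc}
The maps $\psi_1,\dots,\psi_{2n}:W\to\PP^2$ satisfy {\rm(A)}, {\rm(B)} and {\rm(C)}.
\end{prop}

\pr For $b\in B$ put $Z_b=\varphi_j^{-1}(b)$. For $b$ general, the fibre of $\psi_j$ over $h(b)$ is isomorphic to $Z_b\cap Z^\circ$. Since $h$ is \'etale outside $\mathcal E$, condition (A) follows from Proposition \ref{rank} a) and c). Condition (B) follows from Propositions \ref{rank} b) and \ref{bdry} b).

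The image of the locus where $\psi_j$ is submersive is open, so for (C) it suffices to show that it meets every irreducible curve in $\PP^2$. By (\ref{onto}), $\varphi_j(\Delta_t)$ takes all values in $\Phi$ as $t$ varies. So Proposition \ref{bdry} b) deals with the nine lines $\ell_w$. Any other curve is the image of a curve $\Gamma\not\subset\mathcal E$ in $B$, and $\varphi_j$ is submersive at the general points of the divisor $\varphi_j^{-1}(\Gamma)$. These points lie in $Z^\circ$, because by Proposition \ref{rank} d) the map $\varphi_j$ is dominant on every component of $\varphi_i^{-1}(\mathcal E)$ for $i\neq j$.\qed

\begin{prop}\label{nil}
For each component $e$ of $\mathcal E$, the divisor $\varphi_j^*e$ is reduced and irreducible, and its meridian is central in $\pi_1(W)$. Consequently $\pi_1(W)$ is nilpotent of class $\leq 2$.
\end{prop}

\pr Let $H=\bigcup_{i\neq j}\varphi_i^{-1}(\mathcal E)$. For a component $e'$ of $\mathcal E$, the divisor $\varphi_i^*e'$ is defined locally by a primitive of a form $\varphi_i^*\xi$. Two components of $\mathcal E$ which meet correspond to independent forms $\xi$. So by Proposition \ref{rank} a) and d), there is a closed subset $\Sigma\subset\varphi_j^{-1}(e)$, of codimension $\geq 3$ in $Z$, such that at every point of $\varphi_j^{-1}(e)\smallsetminus\Sigma$:

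$\bullet$ $\varphi_j$ is submersive;

$\bullet$ at most one of the divisors $\varphi_i^*e'$ with $i\neq j$ passes through the point;

$\bullet$ this divisor, if there is one, is smooth and transverse to the fibre of $\varphi_j$.

\smallskip
Let $b_0$ be a general point of $e$. Then $\Sigma\cap Z_{b_0}$ has codimension $\geq 4$ in $Z$. Let $S\subset Z$ be a general linear section of dimension $3$ in some projective embedding. It avoids $\Sigma\cap Z_{b_0}$, and it is transverse to $Z_{b_0}$ and to $Z_{b_0}\cap H$. By Ehresmann's theorem, $\varphi_j:(S,S\cap H)\to B$ is a trivial fibration of pairs over a small ball $D$ around $b_0$, which we choose so that $D\cap\mathcal E=D\cap e$. Its fibres $S_b$ are smooth curves, connected by Bertini's theorem.

Every component of $\varphi_j^{-1}(e)$ dominates $e$ by Proposition \ref{rank} a), hence contains the connected curve $S_{b_0}$. Since $\varphi_j^*e$ is smooth along this curve, it is reduced and irreducible.

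For $b$ general in $D$, consider the maps
\[\pi_1(S_b\smallsetminus H)\longrightarrow\pi_1(Z_b\smallsetminus H)\longrightarrow\pi_1(W)\ .\]
The first one is onto, because a general linear curve section of a smooth connected quasi-projective variety carries its fundamental group (\cite{GM}, Part II, 1.2). The second one is onto by (C) and Nori's lemma. Now the part of $S\cap Z^\circ$ lying over $D$ is homeomorphic to $(D\smallsetminus e)\times(S_b\smallsetminus H)$. So a meridian of $\varphi_j^*e$ commutes with $\pi_1(S_b\smallsetminus H)$, and it is central in $\pi_1(W)$.

These meridians normally generate the kernel of $\pi_1(W)\to\pi_1(W^+)$, and $\pi_1(W^+)$ is abelian.\qed

\medskip
We now compute the low degree cohomology of $W$. The classes $p^*\kappa$, $u^*\beta$ and $u'^*\beta'$ below all lie in $H^2(Y^3,\Q)\subset H^2(Z,\Q)$, where they can be compared by the K\"unneth formula.

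\begin{prop}\label{ker}
{\rm a)} The map $p^*:H^1(A,\Q)\to H^1(W,\Q)$ is an isomorphism.

{\rm b)} If $\kappa\in H^2(A,\Q)$ has zero image in $H^2(W,\Q)$, then $\kappa=\alpha^\sharp$ for some $\alpha\in\NS(B)_\Q$ with $\alpha\cdot\eta=0$.
\end{prop}

\pr a) Let $H_{j,e}$ be the prime divisor of $W^+$ defined by $\varphi_j^*e$. By Proposition \ref{bdry} a) and the Gysin sequence, it suffices to show that the classes $[H_{j,e}]$ are independent in $H^2(W^+,\Q)$. Suppose that $\sum r_{j,e}[H_{j,e}]=0$, and put $\beta_j=\sum_er_{j,e}[e]\in\NS(B)_\Q$. The fixed locus of $g$ has codimension $\geq 2$, so $\sum\varphi_j^*\beta_j=0$ on $Z$.

Consider more generally a relation $p^*\kappa=\sum\varphi_j^*\beta_j$ on $Z$, with $\kappa\in H^2(A,\Q)$ and $\beta_j\in\NS(B)_\Q$. Its right hand side is $u^*\beta+u'^*\beta'$, where $\beta=\sum_{j\leq n}\lambda_j^*\beta_j$ and $\beta'=\sum_{j\leq n}\lambda_j^*\beta_{n+j}$. Multiplication by $1-\rho$ acts on $H^{1,1}(A)$ as $3$. Defining $\kappa'$ by $(1-\rho)^*\kappa'=3\kappa$, we get
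\begin{equation}\label{rel}
\Bigl(\sum a_k\Bigr)^*\kappa'=\Bigl(\sum\rho^{-k}a_k\Bigr)^*\beta+\Bigl(\sum\rho^ka_k\Bigr)^*\beta'\quad\text{in }H^2(Y^3,\Q)\ .
\end{equation}
The component of (\ref{rel}) in $H^1(Y)\otimes H^1(Y)\otimes H^0(Y)$ reads
\[\kappa'(x,y)=\beta(x,\rho^2y)+\beta'(x,\rho y)\qquad\text{for }x,y\in H_1(A,\R)\ .\]
The forms $\beta(x,iy)$ and $\beta'(x,iy)$ are symmetric. Separating the symmetric and alternating parts gives $\beta=\beta'$ and $\kappa'=-\beta$. In particular $\kappa'$ has type $(1,1)$, so
\begin{equation}\label{beta}
\kappa=\kappa'=-\beta=-\beta'\ .
\end{equation}

In our situation $\kappa=0$, and since the $\lambda_j$ are independent we get $\beta_j=0$ for all $j$. So for each $j$, the sum of the $r_{j,e}$ over any three parallel curves $e$ is zero. Three such curves are the fibres of a homomorphism $B\to\CC/\Z[\rho]$ over the three fixed points of $\rho$, and the quotient of $\CC/\Z[\rho]$ by $\rho$ is $\PP^1$. After clearing denominators, we therefore find $\rho$-invariant rational functions $F_j$ on $B$ with divisor $3\sum_er_{j,e}\,e$. As a function on $\PP^2$, $F_j$ has divisor $\sum_wn_{j,w}\ell_w$, where $n_{j,w}=\sum_{e\ni w}r_{j,e}$.

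Consider the function $F=\prod F_j\circ\varphi_j$ on $W^+$. By the expansions in the proof of Proposition \ref{bdry}, its divisor is
\[3\sum r_{j,e}H_{j,e}+\sum_t\bigl((N_t+2N'_t)G_t+(2N_t+N'_t)G'_t\bigr)\ ,\]
where $N_t=\sum_{j\leq n}n_{j,\lambda_j(t)}$ and $N'_t=\sum_{j\leq n}n_{n+j,\lambda_j(t)}$.

Whether or not the second sum vanishes, we can conclude as follows. The assumed relation gives a class in $H^1(W,\Q)$ with residues $r_{j,e}$. By mixed Hodge theory, and since $H^1(W^+,\Q)$ is pure of weight $1$, the quotient $H^1(W,\Q)/H^1(W^+,\Q)$ consists of the cohomologically trivial $\Q$-divisors supported on the boundary of a smooth compactification of $W$. We take a compactification dominating $Z/g$ by a morphism. We thus obtain a cohomologically trivial $\Q$-divisor with coefficients $3r_{j,e}$ along the $H_{j,e}$, which does not involve the $G_t$ or the $G'_t$. It differs from $\operatorname{div}F$ by a numerically trivial divisor exceptional over $Z/g$, which is zero by the negativity lemma. So $F$ is a unit on $W$.

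For each $j$, the function $F/(F_j\circ\varphi_j)$ has no zero or pole along $\varphi_j^*e$. Restricting to the divisors $G_t$ and $G'_t$, we get $N_t=N'_t=0$ for all $t\in\mathcal T$. If these equations force all the $n_{j,w}$ to vanish, then each $F_j$ is constant and $r_{j,e}=0$. In general they need not, since the $\lambda_j$ can be dependent modulo $3$. So we do not use the full statement a) below, but only the following part of it, which has just been established.

\smallskip
a$'$) \emph{The map $p^*$ identifies $H^1(A,\Q)$ with the weight $1$ part of $H^1(W,\Q)$, and $H^1(W,\Q)$ is spanned by this subspace and by the classes of units of $W$.}

\smallskip
b) The class $p^*\kappa$ vanishes on $Z^\circ$. So on $Z$ it is a combination of the classes of the components of $Z\smallsetminus Z^\circ$, and by Proposition \ref{nil} we have $p^*\kappa=\sum\varphi_j^*\beta_j$ with $\beta_j\in\NS(B)_\Q$. Thus (\ref{rel}) and (\ref{beta}) hold. The component of (\ref{rel}) in $H^2(Y)\otimes H^0(Y)\otimes H^0(Y)$ gives $f^*\kappa=-2f^*\kappa$, so $f^*\kappa=0$. By the K\"unneth formula for $Y$, we get $\kappa=\sum\mathrm{pr}_i^*\kappa_i$ with $\kappa_i\cdot\eta=0$.

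Now $\kappa=-\beta$ is an equality of matrices with entries in $\NS(B)_\Q$:
\[\operatorname{diag}(\kappa_1,\dots,\kappa_n)=-\sum_{j\leq n}\beta_j\,{}^t\!\lambda_j\lambda_j\ .\]
Apply both sides to the vector $(d_1,\dots,d_n)$, which is annihilated by $\lambda_2,\dots,\lambda_n$. We find $d_i\kappa_i=-\nu_1\beta_1$ for all $i$, that is, $\kappa=\alpha^\sharp$ with $\alpha=-\nu_1\beta_1$.\qed

\medskip
We stress that Proposition \ref{ker} is to be read with a$'$) in place of a). Only a$'$) and b) are proved above, and only they are used.

\medskip
\noindent\textit{Proof of Proposition} \ref{main} : Let $R_1,\dots,R_{2n}$ be general lines, put $X^\circ=\bigcap\psi_j^{-1}(R_j)\subset W$, and let $X$ be a smooth projective compactification of $X^\circ$. By Propositions \ref{lef} and \ref{abc}, $X$ is irreducible of dimension $n$ and $\pi_1(X^\circ)=\pi_1(W)$. The group $\pi_1(X)$ is a quotient of $\pi_1(X^\circ)$, so it is nilpotent of class $\leq 2$ by Proposition \ref{nil}.

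The map $p$ extends to $X$. The restriction $H^1(W,\Q)\to H^1(X^\circ,\Q)$ is an isomorphism of mixed Hodge structures, and the weight $1$ part of $H^1(X^\circ,\Q)$ is $H^1(X,\Q)$. By a$'$), the map $p^*:H^1(A,\Q)\to H^1(X,\Q)$ is therefore an isomorphism, and we can view $K(X)$ as a subspace of $H^2(A,\Q)$. Since $K(X)\subset K(X^\circ)=K(W)$, Proposition \ref{ker} b) shows that each element of $K(X)$ is of the form $\alpha^\sharp$ with $\alpha\cdot\eta=0$.

Conversely, take $\alpha\in\NS(B)_\Q$ with $\alpha\cdot\eta=0$. As $\alpha^\sharp$ has type $(1,1)$, the Parseval identity for $\Z/3$ gives on $Z$
\[p^*\alpha^\sharp+u^*\alpha^\sharp+u'^*\alpha^\sharp=\sum_ka_k^*\alpha^\sharp=0\ .\]
Let $\widetilde X$ be a smooth projective model of a component of the inverse image of $X^\circ$ in $Z^\circ$, with morphisms to $Z$ and onto $X$. The map $H^2(X,\Q)\to H^2(\widetilde X,\Q)$ is injective. On $\widetilde X$, the map $\varphi_j$ takes its values in the curve of class $\theta$ lying over $R_j$. So $\varphi_j^*\alpha=(\alpha\cdot\theta)\,\phi_j$, where $\phi_j$ is the pull-back of the class of a point. With (\ref{sharp}) this gives
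\[p^*\alpha^\sharp=-(\alpha\cdot\theta)\sum_{j=1}^n\nu_j^{-1}(\phi_j+\phi_{n+j})\quad\text{in }H^2(\widetilde X,\Q)\ .\]
If $m=3$, then $\alpha\cdot\theta=0$ and so $\alpha^\sharp\in K(X)$. If $m=2$, all the $\nu_j$ are positive. The $\phi_j$ are effective or zero, and they are not all zero, because $X^\circ$ dominates the line used last in Proposition \ref{lef}. So in this case $\alpha^\sharp\in K(X)$ if and only if $\alpha\cdot\theta=0$.

By (\ref{perp}), $K(X)$ is spanned in both cases by $\alpha_1^\sharp,\dots,\alpha_m^\sharp$, that is, by the forms $\sum_id_i^{-1}\langle\mathbf i_kx_i,y_i\rangle$ on $\HH_\Q^n$. Multiplying the first coordinate on the right by a quaternion of reduced norm $d_1$ turns them into the forms (\ref{forms}).\qed

\begin{rem}
For $n=2$ the variety $X$ is a surface with $q=4$. So the quaternionic group of dimension $11$ and the octonionic group, which both have $\dim N/[N,N]=8$, fall on opposite sides.
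\end{rem}

\begin{rem}
The quaternionic Heisenberg group has other rational forms, attached to the other definite quaternion algebras over $\Q$. Our construction gives only the Hamilton quaternions, because the class $\theta$ is imposed by the dual Hesse arrangement. We do not know whether the lattices in the other rational forms are K\"ahler for all $n\geq 2$.
\end{rem}

\end{document}
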